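\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Loss of rectifiability in 2d water waves]{On the loss of rectifiability of the free surface in 2d water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

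\begin{abstract}
We construct smooth periodic solutions of the 2d irrotational gravity water wave equations whose free surface acquires infinite length in finite time. The bottom is any smooth periodic graph that is not flat. Initially the surface is a graph of small slope and the strong Taylor sign condition holds. At the singular time the velocity is bounded and the surface is still a simple curve, but it contains an arc with no tangent at any point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The background and the main result}
An ideal fluid of unit density occupies a region $\Omega(t)\subset\R^2=\mathbb C$, between a fixed bottom $\Sigma_b$ and a free surface $\Sigma(t)$. Everything is $2\pi$-periodic in the horizontal direction. There is no vorticity and no surface tension, and gravity is the only force. The velocity $\mathbf v$ and the pressure $P$ satisfy
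\begin{equation}\label{euler}
\begin{cases}
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\nabla P-(0,g),\qquad \operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0&\text{in }\Omega(t),\\
P=0,\qquad \Sigma(t)\text{ moves with velocity }\mathbf v&\text{on }\Sigma(t),\\
\mathbf v\cdot\mathbf n=0&\text{on }\Sigma_b.
\end{cases}
\end{equation}

The \emph{strong Taylor sign condition} requires $-\partial P/\partial\mathbf n>0$ on $\Sigma(t)$. Under this condition the problem is locally well posed in Sobolev spaces \cite{Wu,Lannes}, and without it the problem can be ill posed \cite{Ebin}. The condition is automatic in infinite depth \cite{Wu} and over a flat bottom \cite{LannesBook}. Small localized waves in infinite depth are global \cite{IP,AD}. For large solutions there are continuation criteria, which involve the Taylor sign, the geometry of the surface and $\int\|\nabla\mathbf v\|_{L^\infty}dt$; see \cite{IPTT} and its references.

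Less is known about singularities. In the splash singularities of Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{splash}, and of Coutand and Shkoller \cite{CS}, the surface touches itself but stays smooth. The blow-up result of C\'ordoba, Enciso and Grubic \cite{CEG} starts from a surface that already has corners. Luo and Yang \cite{LY} construct flows in which an interior cavity collapses. With surface tension, Carballeira, Castro-L\'opez, Garc\'ia-Ju\'arez, G\'omez-Serrano and Pasquariello \cite{Cap} prove self-similar formation of a corner from locally smooth data asymptotic to a wedge. The recent blow-up theorems for the 3d Euler equations (see \cite{Zheng,ABC}) rest on the stretching of vorticity, which is absent here. Liu and Pego \cite{LP} survey the search for local singularities in potential flow. To our knowledge the following question was open, even for singularities as mild as unbounded curvature.

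\medskip
\noindent\textbf{\emph{Question 1.}} Can a smooth, initially Taylor stable solution of \eqref{euler} lose the regularity of its surface in finite time, without any self-intersection? If so, how rough can the surface become?
\medskip

We show that it can, and that the surface need not even remain rectifiable.

\begin{theorem}\label{main}
Let $g>0$ and $\eta_0>0$, and let $\Sigma_b$ be the graph of a smooth, nonconstant, $2\pi$-periodic function. There exist $T>0$ and a $C^\infty$ solution of \eqref{euler} on $[0,T)$, with Lagrangian parametrization $z(\alpha,t)$ of $\Sigma(t)$, such that:
\begin{itemize}
\item[(1)] $\Sigma(0)$ is a graph of slope at most $\eta_0$, and $-\partial P/\partial\mathbf n>0$ on $\Sigma(0)$.
\item[(2)] The velocity is bounded, and $z$ extends continuously to $\R\times[0,T]$. For every $t\le T$ the curve $z(\cdot,t)$ is injective and has positive distance from $\Sigma_b$.
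\item[(3)] There is an interval $J'$ such that $z(\cdot,T)$ has no tangent line at any $\alpha\in J'$. Every subarc of $z(J',T)$ has infinite length.
\item[(4)] As $t\uparrow T$, the length of one period of $\Sigma(t)$ and its maximal curvature tend to infinity. Moreover $\int_0^T\|\nabla\mathbf v\|_{L^\infty}dt=\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
The solution loses the Taylor sign on part of the surface before time $T$. In conformal variables it is of Gevrey class $2$ on $[0,T)$, and it is the only solution in that class with its initial data; see Theorem \ref{general}. We do not claim uniqueness in $C^\infty$ after the sign is lost, nor stability of the singularity.
\end{remark}

\begin{remark}
The initial velocity is a fast current, and the pressure that it induces over the bottom reverses the Taylor sign. This cannot happen over a flat bottom or in infinite depth, and we make no claim in those cases.
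\end{remark}

\subsection{The difficulty and the strategy}
Near a particle at which the Taylor coefficient is negative, a short wave obeys the toy model
\[
\xi_{tt}=\lambda(\alpha,t)^2|\partial_\alpha|\xi .
\]
Thus a wave of frequency $k$ with slope $\epsilon$ at time $T$ has slope about $\epsilon\exp(-\sqrt k\int_t^T\lambda)$ at time $t$. Adding such a wave to an analytic solution wrinkles the surface at time $T$ and barely changes the initial data. We add infinitely many waves, one after another. There are three difficulties.

\subsubsection{A slope that does not decrease}
To destroy tangents, all the waves must have the same slope $\epsilon$, although the solutions that carry them become arbitrarily rough. We show that, in suitable variables, the leading nonlinear equations for the new wave involve the old solution only through $\lambda$. They are solved particle by particle, so $\epsilon$ is an absolute constant. The new wave multiplies the Taylor coefficient by a positive factor, and the step can be repeated.

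\subsubsection{Errors grow faster than the wave}
Since $\lambda$ varies wildly, an error may be amplified by $e^{C\sqrt k}$ with an uncontrolled constant $C$. We therefore construct an approximate solution with error $\exp(-ck^{0.52})$. We correct it by an energy estimate with a shrinking radius of analyticity, which makes no use of the Taylor sign.

\subsubsection{The return to the stable regime}
Each wave must be continued backward to a time when the Taylor sign holds. The loss on that short interval is controlled uniformly over all the steps, and it is smaller than the decay already gained.

\medskip
Several of these ideas have precedents. Singular vortex sheets were built from growing modes by Duchon and Robert \cite{DR} and by Caflisch and Orellana \cite{CO}. For the Muskat problem, Castro, C\'ordoba, Fefferman and Gancedo \cite{Muskat} passed from the stable regime to the unstable one and then to a loss of $C^4$ regularity. Su \cite{Su} proved that the Taylor coefficient can change sign for water waves with point vortices. He also proved Gevrey-$2$ well-posedness for either sign, by energy estimates in Riemann variables with a decreasing radius. Section \ref{sec:stab} is a stability version of that method; see also \cite{ABZ} for analytic data. Cascades of oscillatory layers were developed by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. Adding a layer to an exact solution, through a profile with Lagrangian phase, a truncated Gevrey expansion and an exact correction, is the scheme of OpenAI's construction for the 3d Euler equations, as presented by Zheng \cite{Zheng}. The conformal formulation below goes back to Dyachenko \cite{Dy} and Ruban \cite{Ruban}.

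\subsection{Outline of the paper}
Section \ref{sec:prelim} sets up the equations. Section \ref{sec:results} states a general blow-up theorem and its inductive step. Section \ref{sec:stab} proves the stability estimate, and Section \ref{sec:approx} constructs the approximate solutions. Section \ref{sec:proof} proves the general theorem. In Section \ref{sec:bottom} we verify its hypothesis over every non-flat bottom and deduce Theorem \ref{main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Governing equations for the free boundary}
Let $\Phi$ be a conformal map of the upper half plane onto the region above $\Sigma_b$, with $\Phi(\zeta+2\pi)=\Phi(\zeta)+2\pi$. It is smooth up to the boundary, and $\Phi'$, $1/\Phi'$ are bounded.

For periodic functions of $u\in\R$, let $\PP$ be the projection onto the frequencies $n\le0$, and let $\PP_+=I-\PP$. For $h>0$ let $\cT_h$ be the multiplier $i\tanh(hn)$. We set $\cT_h^{-1}1=0$. Put
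\[
\mathcal R_hF=\sum_{n>0}e^{-2nh}\,\overline{\hat F(-n)}\,e^{inu}.
\]
Let $\cO_h$ be the real algebra of smooth periodic functions that extend holomorphically in $w=u+iy$ to $-h<y<0$ and are real on $y=-h$. A function $F$ lies in $\cO_h$ if and only if $\hat F(0)\in\R$ and $\PP_+F=\mathcal R_hF$. Equivalently, $\Im F=\cT_h\Re F$.

A \emph{state} is a pair $q=(q_1,q_2)$ with $q_j=\PP q_j$, $\hat q_2(0)\in\R$ and $h:=\Im\hat q_1(0)>0$. We write $\bP$ for the orthogonal projection onto the pairs satisfying the first two conditions. It acts on each component separately. A state determines
\[
\zeta=u+q_1+\mathcal R_hq_1,\qquad V=q_2+\mathcal R_hq_2,\qquad Z=\Phi(\zeta).
\]
The state is \emph{admissible} if $\Im\zeta>0$ and $\zeta_u$ has a continuous periodic logarithm. By reflection across $y=-h$ and the argument principle, $\zeta_w$ then has no zero in the closed strip, so $Y:=1/\zeta_u\in\cO_h$. An admissible state is \emph{embedded} if $\zeta$ is injective on $\R$. In that case $Z$ maps the strip conformally onto a fluid region with bottom $\Sigma_b$.

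With $\mu=|\Phi'(\zeta)|^{-2}$, define
\begin{gather*}
H=\tfrac12\mu|V|^2+g\Im\Phi(\zeta),\qquad S=\mu\bar V,\qquad \Gamma=2\partial_\zeta H=\mu_\zeta|V|^2-ig\Phi'(\zeta),\\
X=SY,\qquad B=SV_u+\Gamma\zeta_u,\\
b=\mathfrak b_hX:=\Re X-\cT_h^{-1}\Im X,\qquad A=\mathfrak a_hB:=\cT_h\Re B-\Im B .
\end{gather*}
The functions $b$ and $A$ are real. Since $B=H_u-iH_y$, we have
\begin{equation}\label{AH}
A=\cT_hH_u+H_y .
\end{equation}
The evolution equation is
\begin{equation}\label{WW}
q_t=\cN(q):=\bP\big(S-b\zeta_u,\ -bV_u-\Gamma-iAY\big).
\end{equation}

\begin{lemma}\label{equiv}
A smooth admissible solution of \eqref{WW} satisfies
\begin{equation}\label{full}
\zeta_t+b\zeta_u=S,\qquad V_t+bV_u=-\Gamma-iAY .
\end{equation}
If it is embedded, it gives a solution of \eqref{euler} with $\bar{\mathbf v}\circ Z=V/\Phi'(\zeta)$ and $-\partial P/\partial\mathbf n=A/|Z_u|$.
\end{lemma}

\begin{proof}
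Put $G=X-b$ and $\Psi=(1+i\cT_h)H\in\cO_h$, so that $\Psi_u=B+iA$. Then \eqref{full} reads
\begin{equation}\label{holo}
\zeta_t=G\zeta_u,\qquad V_t=GV_u-Y\Psi_u .
\end{equation}
If $\gamma$ is the mean of $\Im X$, then $G-i\gamma\in\cO_h$. The mean of the first component of \eqref{WW} therefore gives $\dot h=\gamma$. Differentiating the reality conditions on $y=-h(t)$ shows that $\zeta_t-i\dot h\zeta_u$ and $V_t-i\dot hV_u$ lie in $\cO_h$. So the two sides of each equation in \eqref{holo} differ by an element of $\cO_h$. By \eqref{WW} its projection vanishes, hence it vanishes.

The field $\mathbf v$ is incompressible and irrotational. It is tangent to $\Sigma_b$ because $V$ is real there. The first equation in \eqref{full} says $Z_t+bZ_u=\mathbf v$. Equations \eqref{holo} extend to the strip and give $\mathbf v_t=-\nabla\Re\Psi$ at a fixed point of space. This is Euler's equation with $P=\Re\Psi-H$. On $y=0$ we have $P=0$ and $P_y=-A$.
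\end{proof}

\subsection{Function spaces}
Let $|F|_r=\sup_{|\Im u|\le r}|F|$. On such strips, conjugates and real parts are understood as the holomorphic extensions of their values on $\R$. The Gevrey-$2$ space $G_\rho$ has norm $\sup_ne^{\rho\sqrt{|n|}}|\hat F(n)|$.

An \emph{analytic solution} is an admissible solution that is continuous in time with values in the bounded holomorphic functions on some strip. By \eqref{WW} it is smooth in time. The functions $\partial_u\cN_1$ and $\cN_2$ are affine in the first derivatives of $(\zeta_u,V)$. Hence, near an analytic admissible state,
\[
\|\cN(q)-\cN(q')\|_{r'}\le \frac{C}{r-r'}\|q-q'\|_r\quad(r'<r),\qquad
\|q\|_r=\sum_n e^{r|n|}\big((1+|n|)|\hat q_1(n)|+|\hat q_2(n)|\big).
\]
The abstract Cauchy--Kowalevski theorem \cite{Nishida} states that this bound gives local existence and uniqueness in the scale. So analytic admissible data have a unique local analytic solution.

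\subsection{Operator estimates}
We call a real-linear operator \emph{smoothing} if its kernel is analytic in a fixed strip. Inspection of the symbols gives
\begin{equation}\label{symbols}
\mathfrak b_hX=2\Re\PP_+X+\cdots,\qquad \mathfrak a_hB=2\Re(i\PP_+B)+\cdots .
\end{equation}
The omitted operators, like $\mathcal R_h$, are smoothing and depend analytically on $h$.

Calder\'on's commutator estimate \cite{Cal} gives, for $F=\PP F$,
\begin{equation}\label{calderon}
\|\PP_+(cF_u)\|_{L^2}+\|\partial_u\PP_+(cF)\|_{L^2}\le C\|c_u\|_{L^\infty}\|F\|_{L^2}.
\end{equation}
Finally, if $|c|\le1$ and $|c_u|\le K$ with $K\ge 1$, then
\begin{equation}\label{half}
\|(K+|\partial_u|)^{\pm1/2}(cF)\|_{L^2}\le C\|(K+|\partial_u|)^{\pm1/2}F\|_{L^2}.
\end{equation}
This follows by interpolation and duality from the exponents $0$ and $1$. Both inequalities hold on every horizontal line.

\section{The main results: quantitative statements}\label{sec:results}

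\begin{definition}
An embedded analytic solution, defined near $t=0$, \emph{loses the Taylor sign transversally} if $A(\cdot,0)\ge0$ vanishes at exactly one point $u_*$ of a period, and $A_t(u_*,0)<0$.
\end{definition}

For such a solution, $A>0$ everywhere for small $t<0$. Since $A_u(u_*,0)=0$, we also have $A<0$ for small $t>0$ along the particle through $u_*$.

\begin{theorem}\label{general}
Suppose that $q^*$ loses the Taylor sign transversally. There are times $t_0<0<T$, with $t_0$ as close to $0$ as we wish, and embedded solutions $q$ on $[t_0,T)$, with $q(t_0)$ arbitrarily close to $q^*(t_0)$ in $C^\infty$, such that:
\begin{itemize}
\item[(a)] Conclusions (2)--(4) of Theorem \ref{main} hold, with initial time $t_0$.
\item[(b)] For every $T'<T$ there is $\rho>0$ with $q\in C([t_0,T'];G_\rho)$. No other admissible solution with this property has the same initial value.
\end{itemize}
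\end{theorem}

We now describe the inductive step. Fix $t_0<t_1<T$ with $\tau:=t_1-t_0$ and $T-t_1$ at most $1$. Fix a compact interval $J$ of length less than $2\pi$, and a compact interval $J'$ in its interior. We label the particles of a solution by their position at time $t_1$:
\[
U_t=b(U,t),\qquad U(\alpha,t_1)=\alpha,\qquad z(\alpha,t)=Z(U(\alpha,t),t),\qquad \kappa=1/U_\alpha .
\]
Where $A<0$, define, as functions of $(\alpha,t)$,
\begin{equation}\label{lambda}
\lambda=\Big(\frac{-A\mu\kappa}{|\zeta_u|^2}\Big)^{1/2},\qquad \Theta(t)=\frac12\int_t^T\min_{\alpha\in J}\lambda(\alpha,t')\,dt' .
\end{equation}

\begin{definition}
Given $M_*\ge1$ and $0<\Theta_*\le1$, let $\cS$ be the set of embedded analytic solutions on $[t_0,T]$ such that:
\begin{itemize}
\item[(S1)] On $\R\times[t_0,t_1]$, the quantities $\Im\zeta$, $1/\Im\zeta$, $|\zeta_u|$, $|Y|$, $|V|$, $|V_u|$, $|b_u|$, $|A|$, $|\zeta_{uu}|$ are less than $M_*/2$.
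\item[(S2)] $A(U(\alpha,t),t)<0$ for $(\alpha,t)\in J\times[t_1,T]$.
\item[(S3)] $\Theta(t_1)>\Theta_*$.
\end{itemize}
\end{definition}

Nothing quantitative is required near time $T$. Below, $C_M$ is the constant of Proposition \ref{stab}.

\begin{proposition}\label{step}
There is an absolute constant $\epsilon>0$ with the following property. Assume $\tau\le\Theta_*/(100C_{M_*})$, and let $q^0\in\cS$. For all large integers $k$ there is $q^k\in\cS$ such that, as $k\to\infty$:
\begin{itemize}
\item[(i)] $\zeta^k\to\zeta^0$, $V^k\to V^0$ and $z^k\to z^0$ uniformly on $\R\times[t_0,T]$.
\item[(ii)] For each $T'\in[t_1,T)$, $q^k\to q^0$ in $C([t_0,T'];G_\rho)$, where
\[
\rho=\tfrac1{30}\min\Big\{\Theta_*,\ \Theta^0(T')\big(\max_{\R\times[t_1,T']}\kappa^0\big)^{-1/2}\Big\}.
\]
\item[(iii)] For each $\alpha\in J'$ there are $\alpha',\alpha''=\alpha+o(1)$ such that the chords from $z^k(\alpha,T)$ to $z^k(\alpha',T)$ and to $z^k(\alpha'',T)$ have length at least $c/k$ and make an angle in $[\epsilon/10,\pi/4]$. The constant $c>0$ and the $o(1)$ are uniform in $\alpha$.
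\end{itemize}
\end{proposition}

\section{Stability without the Taylor sign condition}\label{sec:stab}

\begin{proposition}\label{stab}
For every $M\ge1$ there is $C_M\ge1$ such that the following holds for all $k\ge2$. Let $I=[s_0,s_1]$ have length at most $1$. Let $Q\in[1,k]$, let $\ell:I\to[1,k]$ be continuous, and let $r:I\to[k^{-2},1/C_M]$ be $C^1$, with
\begin{equation}\label{radius}
-r'\ge C_M(\ell r+1/Q).
\end{equation}
Let $q^a$ be a $C^1$ path of admissible states with $M^{-1}\le\Im\zeta\le M$ on $\R$ and, for $|\Im u|\le2r(t)$,
\begin{equation}\label{hyp}
|\zeta_u|,|Y|,|V|\le M,\qquad |V_u|,|b_u|,|A|\le M\ell,\qquad |\zeta_{uu}|\le MQ\ell .
\end{equation}
Put
\[
\Lambda=C_M\Big(Q\int_I\ell\,dt+\log k\Big),\qquad \varepsilon=\sup_I|q^a_t-\cN(q^a)|_{2r(t)} .
\]
If $\varepsilon\le e^{-2\Lambda}$, there is an analytic solution on $I$ with $q(s_0)=q^a(s_0)$ and $|q-q^a|_{r(t)}\le\varepsilon e^\Lambda$. The same holds with the direction of time reversed.
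\end{proposition}

\begin{proof}
Constants in this proof depend only on $M$.

\emph{Step 1. The linearized equation.}
Consider $d_t=\cN'(q^a)d+F$. Let $\|f\|^2=\sum e^{2r|n|}|\hat f(n)|^2$. This norm is comparable to the $L^2$ norm on the two lines $\Im u=\pm r$. For $f=\PP f$ it is the normalized $L^2$ norm on the line $\Im u=r$. Put
\[
\cE(d)=\|d_1\|^2+\|\partial_ud_1\|^2+Q^2\|d_2\|^2,\qquad \cE=\cE(d),\qquad \mathcal D=\cE(|\partial_u|^{1/2}d).
\]
Write $\delta$ for the variation in the direction $d$. Because $\zeta_u,V,Y\in\cO_h$, the functions $\delta\zeta-d_1$, $\delta V-d_2$ and $\PP_+\delta Y$ are given by smoothing operators. They and their first two derivatives are $O(\cE^{1/2})$. Also $|S_u|+|b|\lesssim\ell$ and $|Y_u|\lesssim Q\ell$.

We have
\[
\delta X=Y\delta S+S\delta Y,\qquad \delta B=S\,\partial_u\delta V+V_u\delta S+\zeta_u\delta\Gamma+\Gamma\partial_u\delta\zeta .
\]
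Use \eqref{symbols}, and apply \eqref{calderon} to $\partial_u\PP_+(S\,\PP\delta Y)$ and $\PP_+(S\,\partial_ud_2)$. This gives
\[
\|\delta b\|\lesssim\cE^{1/2},\qquad \|\delta A\|\lesssim\ell\cE^{1/2},\qquad
\|\partial_u\delta b-2\Re\PP_+(Y\mu\,\partial_u\bar d_2)\|\lesssim Q\ell\cE^{1/2}.
\]
Apart from $F$, the linearized equations therefore read
\begin{align*}
\partial_td_1&=O(\ell\cE^{1/2}),\\
\partial_t\partial_ud_1+\PP(b\,\partial_u^2d_1)&=\PP\big(\mu\,\partial_u\bar d_2-2\zeta_u\Re\PP_+(Y\mu\,\partial_u\bar d_2)\big)+O(Q\ell\cE^{1/2}),\\
\partial_td_2+\bP(b\,\partial_ud_2)&=O(\ell\cE^{1/2}).
\end{align*}

On the line $\Im u=r$, the imaginary part of the values of $b$ is $O(\ell r)$, and $b_u=O(\ell)$. Integrate by parts for the real part, and use \eqref{half} with $K=1/r$ for the imaginary part. The transport terms then contribute at most $C\ell(\cE+r\mathcal D)$ to $\dot\cE$. By \eqref{half} with $K=Q\ell$, the terms containing $\partial_u\bar d_2$ contribute at most $C(\mathcal D/Q+\ell\cE)$. Hence
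\[
\dot\cE\le(2r'+C\ell r+C/Q)\,\mathcal D+CQ\ell\,\cE+2\cE^{1/2}\cE(F)^{1/2}.
\]
If $C_M$ is large, the first term is nonpositive by \eqref{radius}. The estimate also holds for Fourier truncations of the equation. So there is a solution with $d(s_0)=0$, and
\begin{equation}\label{linear}
\sup_I\cE^{1/2}\le e^{CQ\int_I\ell}\,\sup_I\cE(F)^{1/2}.
\end{equation}
The argument works equally with $2M$ in place of $M$, and with any radius $cr$, $1\le c\le2$.

\emph{Step 2. Newton's method.}
Put $r_j=(1+2^{-j})r$ and $q_{(0)}=q^a$. Let $\varepsilon_j$ be the size of the residual of $q_{(j)}$ on the strip $r_j(t)$. Solve the equation linearized at $q_{(j)}$, with minus this residual as forcing and with radius $(r_j+r_{j+1})/2$. Add the solution $d_{(j)}$ to $q_{(j)}$. By \eqref{linear}, Cauchy's estimates and Taylor's formula,
\[
|d_{(j)}|_{r_{j+1}}\le(2^jk)^Ce^{CQ\int\ell}\varepsilon_j,\qquad
\varepsilon_{j+1}\le(2^jk)^Ce^{2CQ\int\ell}\varepsilon_j^2 .
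\]
The first bound also holds for three derivatives of $d_{(j)}$.

For $C_M$ large, induction gives $\varepsilon_j\le\varepsilon e^{-j\Lambda/2}$. It also shows that the iterates remain admissible and satisfy the hypotheses with $2M$. Their limit is the required solution. Time is reversed by the symmetry $(t,V)\mapsto(-t,-V)$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Fix $q^0\in\cS$, and let $\kappa,\lambda,\Theta$ refer to it. Constants may depend on $q^0$ unless they are called absolute. They never depend on $k$, which is large.

We regard functions of $(u,t)$, $t\in[t_1,T]$, as functions of $(\alpha,t)$ through the analytic change of variable $u=U^0(\alpha,t)$. Thus $\partial_u=\kappa\partial_\alpha$, and $D_t=\partial_t+b^0\partial_u$ is the time derivative at fixed $\alpha$.

Let $s=21/20$. Fix a cutoff $\chi$ of Gevrey class $s$, with $0\le\chi\le1$, supported in the interior of $J$ and equal to $1$ near $J'$. Put
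\[
N=\lceil k^{0.52}\rceil,\qquad \omega=\sqrt k\,\lambda,\qquad E(\alpha,t)=\exp\Big(\frac34\int_t^T\omega\,dt'\Big)\ge e^{\sqrt k\,\Theta(t)} .
\]

\subsection{Profiles and their norms}
A \emph{profile} is a function $F=\sum_nF_n(\alpha,t)e^{in\theta}$. Write $\av F=F_0$, and let $\Pi_+$ and $\Pi_-$ be the projections onto $n>0$ and $n<0$. A \emph{slow} function is one that does not depend on $\theta$. Put $n_*=\max(|n|,1)$. For $m\le4N$ we use the norms
\begin{align*}
\|F\|_m&=\sum_n\sum_{j\le m}\frac{\sigma^j}{j!^s}\,2^{|n|}\sup_{\alpha,t}E^{n_*}|\partial_\alpha^jF_n|
&&\text{for profiles supported in }\operatorname{supp}\chi,\\
[F]_m&=\sum_{j\le m}\frac{\sigma^j}{j!^s}\sup_te^{\sqrt k\Theta}\|\partial_\alpha^jF\|_{C^{1/10}}
&&\text{for slow functions}.
\end{align*}
The small constant $\sigma>0$ depends on $q^0$ and $\chi$, and is fixed in Lemma \ref{solver}. The following facts hold uniformly in $m$.

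\begin{itemize}
\item[(F1)] By Leibniz' rule both norms are submultiplicative, and $\|FG\|_m\le[F]_m\|G\|_m$. Multiplication by an analytic function built from $q^0$ is bounded. In particular, small elements may be substituted into power series with such coefficients.

\item[(F2)] The derivative $\partial_\alpha$ lowers $m$ by one and has norm at most $(4N)^s/\sigma\le k^{0.55}$. Interpolating $C^{1/10}$ between $C^0$ and $C^1$ gives $[\av F]_{m-1}\le Ck^{0.055}\|F\|_m$.

\item[(F3)] The operator $\PP_+$ differs from the corresponding projection in the variable $\alpha$ by a smoothing operator. Indeed, for an analytic circle diffeomorphism $U$, the kernel
\[
U'(\alpha')\cot\tfrac{U(\alpha)-U(\alpha')}2-\cot\tfrac{\alpha-\alpha'}2
\]
is analytic. So $\PP_+$, $\cT_h$, $\mathfrak a_h$ and $\mathfrak b_h$ are bounded for $[\,\cdot\,]_m$. If $c$ is analytic, the commutator of $\PP_+$ with $c\partial_u$ is smoothing. Smoothing operators remain bounded after composition with derivatives.

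\item[(F4)] Since $-\Theta'\ge c>0$, the solution of $D_tf=F$, $f(t_1)=0$, satisfies $[f]_m\le Ck^{-1/2}[F]_m$. The same bound holds, in each component, for the solution $f=\bP f$ of
\[
f_t+\bP(b^0f_u)=\bP F,\qquad f(t_1)=0.
\]
This equation is solvable by the energy method. It reads $D_tf=\bP F+(I-\bP)(b^0f_u)$, and the last term is smoothing by (F3), so it is absorbed for large $k$.
\end{itemize}

The next lemma has an absolute constant because the weight $E$ follows each particle.

\begin{lemma}\label{solver}
Let $\sigma$ be small. Let $F_1,F_2$ be profiles supported in $\operatorname{supp}\chi$ with only negative harmonics, and let $\epsilon\ge0$. Then
\begin{equation}\label{ode}
D_t\xi=\omega(-\eta+F_1),\qquad D_t\eta=\omega(-i\xi_\theta+F_2)
\end{equation}
has a solution of the same type, linear in $(\epsilon,F_1,F_2)$, with
\[
\|\xi_\theta\|_m+\|\eta_\theta\|_m\le C_0(\epsilon+\|F_1\|_m+\|F_2\|_m).
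\]
The constant $C_0$ is absolute. If $F_1=F_2=0$, the solution is $\xi=-\eta=\epsilon\chi\,e^{-\int_t^T\omega}e^{-i\theta}$.
\end{lemma}

\begin{proof}
Consider the coefficients of $e^{-in\theta}$, for which $-i\xi_\theta=-n\xi$. Let $|\cdot|$ denote the supremum with weight $E^n$.

For $n\ge2$ we take zero data at $t_1$. Since $\int_{t_1}^t\omega E^{-n}\le\frac4{3n}E^{-n}(t)$,
\[
n|\xi|\le\tfrac43(|\eta|+|F_1|),\qquad n|\eta|\le\tfrac43(n|\xi|+|F_2|).
\]
As $\frac{16}{9n}\le\frac89$, this gives $n|\xi|+n|\eta|\le C(|F_1|+|F_2|)$.

For $n=1$, the functions $p_\pm=\xi\mp\eta$ satisfy $D_tp_\pm=\omega(\pm p_\pm+F_1\mp F_2)$. We impose $p_-(t_1)=0$ and $p_+(T)=2\epsilon\chi$. Since $\frac34<1$, integration gives $|p_\pm|\le2\epsilon+4(|F_1|+|F_2|)$.

Applying $\partial_\alpha^j$ to \eqref{ode} adds to $\partial^j_\alpha F_1$ the term
\[
\sum_{l\ge1}\binom jl\frac{\partial_\alpha^l\lambda}{\lambda}\,\partial_\alpha^{j-l}(F_1-\eta),
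\]
and it adds a similar term to $\partial_\alpha^jF_2$. Choose $\sigma$ so that $\sum_{l\ge1}\sigma^ll!^{-s}\sup_{J\times[t_1,T]}|\partial^l_\alpha\lambda/\lambda|$ is below a small absolute constant, and $\sum_j\sigma^jj!^{-s}\sup|\chi^{(j)}|\le2$. The added terms are then absorbed after summing over $j$.
\end{proof}

\subsection{The profile equations}
The unknown is $W=(\xi,\eta,f,\psi)$. The profiles $\xi,\eta$ are supported in $\operatorname{supp}\chi$ and have only negative harmonics. The pair $f=\bP f$ is slow, and $\psi$ is slow and real. A superscript $1$ marks the quantities attached to the state $q^1=q^0+f$, and $h$ is the depth parameter of $q^1$. We set
\begin{equation}\label{ansatz}
\zeta=\zeta^1+\frac{\zeta_u^0}{k\kappa}\,\xi,\qquad V=V^1+\frac{\lambda\,\overline{\zeta_u^0}}{\sqrt k\,\mu^0\kappa}\,\eta .
\end{equation}
Profiles will be evaluated at the corrected phase:
\[
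F^\flat(\alpha,t)=F\big(\alpha,k(\alpha+\psi(\alpha,t)),t\big).
\]
Accordingly we replace $\partial_u$ by $\partial=\kappa(\partial_\alpha+k(1+\psi_\alpha)\partial_\theta)$, and $D_t$ by $D_t+k(D_t\psi)\partial_\theta$. We define $H,S,\Gamma,Y,X,B$ by the formulas of Section \ref{sec:prelim}, with $\partial$ in place of $\partial_u$. Following \eqref{symbols}, we put
\begin{equation}\label{liftedops}
b=2\Re\Pi_+X+\mathfrak b_h\av X,\qquad A=2\Re(i\Pi_+B)+\mathfrak a_h\av B .
\end{equation}

Write $\tilde b=b-\av b$ and $\beta=\av b-b^0$. We require
\begin{equation}\label{phase}
D_t\psi=-\beta\kappa(1+\psi_\alpha).
\end{equation}
This removes the mean drift from the fast variable, and \eqref{full} becomes
\begin{equation}\label{lifted}
(D_t+\beta\kappa\partial_\alpha+\tilde b\,\partial)\zeta=S,\qquad
(D_t+\beta\kappa\partial_\alpha+\tilde b\,\partial)V=-\Gamma-iAY .
\end{equation}
None of $\zeta$, $V$, $Y$, $X-b$ and $B+iA$ has positive harmonics. By the form \eqref{holo} of the equations, the positive harmonics of \eqref{lifted} hold identically. We impose the negative harmonics and the projection $\bP$ of the mean. Together with \eqref{phase}, these are the \emph{profile equations}.

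Let $\mathbb B_m$ be the unit ball of the norm
\[
\max\Big\{\frac{\|\xi_\theta\|_m+\|\eta_\theta\|_m}{2C_0\epsilon},\ \ k^{0.8}[f_1]_m,\ \ k^{0.6}[f_2]_m,\ \ k^{0.8}[\psi]_m\Big\},
\]
where $\epsilon$ is a small absolute constant. In Lemma \ref{structure} and its proof, $O(k^{a})$ denotes the sum of a slow function and a profile supported in $\operatorname{supp}\chi$ with two properties. Their norms of order $m-2$ are at most $Ck^a$, and they depend on $W\in\mathbb B_m$ with Lipschitz constant $Ck^a$. Put
\[
b_*=2\Re\Pi_+\frac{\bar\eta}{1+\xi_\theta},\qquad A_*=2\Re\big(i\Pi_+(\bar\eta\eta_\theta)\big)-\Im\av{\bar\eta\eta_\theta}.
\]

\begin{lemma}\label{structure}
For $W\in\mathbb B_m$,
\begin{equation}\label{leading}
\partial\zeta=\zeta_u^0(1+\xi_\theta)+O(k^{-1/4}),\qquad A=A^0(1-A_*)+O(k^{-1/4}),\qquad b-b^0=O(k^{-0.44}).
\end{equation}
The profile equations consist of \eqref{ode} together with
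\[
f_t+\bP(b^0f_u)=\bP(F_3,F_4),\qquad D_t\psi=F_5 .
\]
Here $F_3,F_5=O(k^{-0.44})$ and $F_4=O(k^{-1/4})$ are slow, and
\begin{align*}
F_1&=\eta-\Pi_-\big(b_*(1+\xi_\theta)\big)+O(k^{-1/4}),\\
F_2&=i\xi_\theta-\Pi_-(b_*\eta_\theta)+i\Pi_-\frac{1-A_*}{1+\xi_\theta}+O(k^{-1/4}).
\end{align*}
\end{lemma}

\begin{proof}
No term below uses (F2) more than twice in succession.

\emph{The state $q^1$.}
By (F2), $\zeta_u^1-\zeta_u^0=O(k^{-1/4})$, $\psi_\alpha=O(k^{-1/4})$ and $V_u^1-V_u^0=O(k^{-0.05})$. Expanding, we find
\[
X^1-X^0=-S^0(Y^0)^2\partial_uf_1+O(k^{-1/2}),\qquad B^1-B^0=S^0\partial_uf_2+O(k^{-1/4}).
\]
Since $f=\bP f$, (F3) and \eqref{symbols} show that $\mathfrak b_h$ and $\mathfrak a_h$ act on the two displayed terms as smoothing operators. Hence
\[
b^1-b^0=O(k^{-1/2}),\qquad A^1-A^0=O(k^{-1/4}).
\]

\emph{The oscillations.}
From \eqref{ansatz} we obtain the first formula in \eqref{leading}, and
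\[
\partial V=\sqrt k\,\frac{\lambda\overline{\zeta_u^0}}{\mu^0}\,\eta_\theta+(V_u^0+O(k^{1/4})),\qquad
\tilde S:=S-S^1=\frac{\lambda\zeta_u^0}{\sqrt k\,\kappa}\,\bar\eta+O(k^{-1}).
\]
Also $\tilde\Gamma:=\Gamma-\Gamma^1=O(k^{-1/2})$. The products $S^1Y$, $S^1\partial V$ and $\Gamma^1\partial\zeta$ have no positive harmonics, and their means are $X^1$, $S^1V_u^1$ and $\Gamma^1\zeta^1_u$. Therefore
\[
\tilde b=2\Re\Pi_+(\tilde SY)=\frac{\lambda}{\sqrt k\,\kappa}\,b_*+O(k^{-3/4}).
\]

Put $X'=\av X-X^1=\av{\tilde SY}$ and $H'=\av H-H^1$. In the Taylor expansion of $H$ about $(\zeta^1,V^1)$, the linear term has mean zero. So $H'$ is $O(k^{-1})$ in the profile norm, while $X'$ is $O(k^{-1/2})$ in that norm. By (F2), as slow functions,
\[
X'=O(k^{-0.44}),\qquad H'_u=O(k^{-0.39}),\qquad \beta=b^1-b^0+\mathfrak b_hX'=O(k^{-0.44}).
\]
This proves the bounds for $b-b^0$ and $F_5$.

Next let $\tilde B=\tilde S\,\partial V+\tilde\Gamma\,\partial\zeta$. By \eqref{lambda}, $\tilde B=-A^0\bar\eta\eta_\theta+O(k^{-1/4})$. Since $\Re B=\partial H$, we have $\Re\av{\tilde B}=H'_u$. Hence
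\[
A=A^1+\cT_hH'_u+2\Re(i\Pi_+\tilde B)-\Im\av{\tilde B},
\]
which gives the formula for $A$ in \eqref{leading}.

\emph{The negative harmonics.}
Apply $\Pi_-$ to \eqref{lifted} and divide by the coefficients of $\xi$ and $\eta$ in \eqref{ansatz}. The terms coming from $\Pi_-\tilde S$, from $\Pi_-\tilde\Gamma$ and from $D_t$ of these coefficients are $\omega\,O(k^{-1/2})$. Here we use $\Pi_-\bar\eta=0$. The terms containing $\beta\kappa\partial_\alpha$ are $\omega\,O(k^{-0.39})$. Using $-A^0/\zeta_u^0=\lambda^2\overline{\zeta_u^0}/(\mu^0\kappa)$, we are left with the stated $F_1$ and $F_2$.

\emph{The mean.}
For profiles without positive harmonics, the mean of a product is the product of the means. So the mean of \eqref{holo} is
\begin{align*}
D_t\zeta^1&=S^1+(X'-\beta)\zeta_u^1,\\
D_tV^1&=-\Gamma^1-iA^1Y^1+(X'-\beta)V_u^1-Y^1(1+i\cT_h)H'_u .
\end{align*}
Subtract the equations for $q^0$ and apply $\bP$. The functions $\zeta^1-\zeta^0-f_1$ and $V^1-V^0-f_2$ are given by smoothing operators, so they and their derivatives are $O(k^{-0.6})$. The estimates above give the bounds for $F_3$ and $F_4$.
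\end{proof}

\subsection{The iteration}
Given $W$, compute $F_1,\dots,F_5$ and solve the resulting linear equations by Lemma \ref{solver} and (F4). Call the result $\mathcal F(W)$.

The explicit parts of $F_1$ and $F_2$ are universal power series in $\eta,\xi_\theta,\eta_\theta$ and their conjugates, without constant or linear terms. Their size is at most $C\epsilon^2$, and their Lipschitz constant with respect to $\|\xi_\theta\|+\|\eta_\theta\|$ is at most $C\epsilon$, with $C$ absolute. The new $f_1$ and $\psi$ are $O(k^{-0.94})$, and the new $f_2$ is $O(k^{-0.75})$. So for a small absolute $\epsilon$ and all large $k$,
\[
\mathcal F:\mathbb B_m\to\mathbb B_{m-2}\quad\text{has Lipschitz constant at most }\tfrac12\qquad(2\le m\le4N).
\]

Let $W=\mathcal F^{N+1}(0)\in\mathbb B_{2N-2}$. The last two iterates differ by at most $2^{-N}$ at order $2N-2$. Hence $W$ solves the profile equations up to an error $k^C2^{-N}$ at order $2N-4$. The linear equations that define $W$ also bound $D_tW$ by $k^C$, with the loss of one derivative in $\theta$ and one in $\alpha$. By Lemma \ref{solver}, for large $k$,
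\begin{equation}\label{shape}
|\xi_\theta|\le C\epsilon,\qquad |A_*|\le C\epsilon^2,\qquad |\xi_\theta+i\epsilon\chi e^{-i\theta}|\le C\epsilon^2\ \text{ at }t=T,
\end{equation}
where $C$ is absolute.

\subsection{Return to one variable}
Call a function \emph{negligible} if each of its $C^j(\R)$ norms is $O(e^{-ck^{0.52}})$, uniformly in $t$. Put $\bar\kappa(t)=\max_\alpha\kappa(\alpha,t)\ge1$ and
\[
R(t)=\frac1{16\bar\kappa(t)}\Big(\frac{\Theta(t)}{\sqrt k}+\frac1k\Big).
\]
For a profile $F$, let $F^\sharp=\sum_{|n|\le N}p_n(\alpha,t)e^{ink\alpha}$. Here $p_n$ is the Fourier series in $\alpha$ of $F_ne^{ink\psi}$, truncated to frequencies of modulus at most $k^{0.9}$.

\begin{lemma}\label{eval}
Suppose that, pointwise,
\[
\sum_{j\le N}\frac{\sigma^j}{j!^s}|\partial_\alpha^jF_n|\le\gamma_n(t):=(2/3)^{|n|}e^{-n_*\sqrt k\,\Theta(t)} .
\]
Then $F^\sharp-F^\flat$ is negligible. As a function of $u$, $|F^\sharp|_{R(t)}\le Ce^{-\sqrt k\Theta/2}$ with $C$ absolute. If $\av F=0$, then $\PP_+F^\flat-(\Pi_+F)^\flat$ is negligible, and so is the image of $F^\flat$ under any smoothing operator.
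\end{lemma}

\begin{proof}
At a fixed point, the quantity $\sum_{j\le N}(k^{-0.2}\sigma)^jj!^{-s}|\partial_\alpha^j\,\cdot\,|$ is submultiplicative. Since $\psi$ is real and $[\psi]_N\le k^{-0.8}$, its value on $e^{ink\psi}$ is at most $e^{|n|}$. For $|n|\le N$ it follows that
\[
|\partial_\alpha^N(F_ne^{ink\psi})|\le\gamma_n(ek^{0.75})^N .
\]
So the part discarded in $p_n$ is at most $2^{-N}\gamma_n$, with any fixed number of derivatives. The harmonics $|n|>N$ are negligible as well.

We also get $|p_n|\le2\gamma_n$ on $\R$. By Bernstein's inequality, $|F^\sharp|\le2\sum\gamma_ne^{2n_*k|\Im\alpha|}$. On the strip $|\Im u|\le R$ we have $|\Im\alpha|\le2\bar\kappa R$. Since $\frac23e^{1/4}<1$, the stated bound follows.

For $n\ne0$, the $\alpha$-frequencies of $p_ne^{ink\alpha}$ have the sign of $n$ and modulus at least $|n|k/2$. The last assertion now follows from (F3).
\end{proof}

Define
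\[
q^a=q^0+\bP\big((\zeta-\zeta^0)^\sharp,\ (V-V^0)^\sharp\big),\qquad \ell(t)=1+\sqrt k\,e^{-\sqrt k\Theta(t)/2}.
\]

\begin{lemma}\label{approx}
There are $M$ and $c>0$, independent of $k$, such that the following holds. The path $q^a$ is admissible, $M^{-1}\le\Im\zeta^a\le M$ on $\R$, and \eqref{hyp} holds with $Q=\sqrt k$ for $|\Im u|\le cR(t)$. On that strip its residual is $O(e^{-ck^{0.52}})$. The functions $\zeta^a,V^a,b^a,A^a$ differ negligibly from $\zeta^\flat,V^\flat,b^\flat,A^\flat$. Finally,
\begin{equation}\label{fourier}
|\widehat{q^a-q^0}(n,t)|\le C\exp\Big(-\frac{\sqrt k\,\Theta(t)}2-\frac{|n|\,\Theta(t)}{16\bar\kappa(t)\sqrt k}\Big).
\end{equation}
\end{lemma}

\begin{proof}
After subtracting their values for $q^0$ and dividing by a power of $k$, all the profiles above satisfy the hypothesis of Lemma \ref{eval}. So do their derivatives of fixed order in $\alpha,\theta$, and the first time derivatives of $\zeta$ and $V$. In particular \eqref{fourier} holds, and $\zeta^a-\zeta^\flat$, $V^a-V^\flat$ are negligible.

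The operation $\flat$ commutes with pointwise functions and with the derivatives we have defined. By Lemma \ref{eval} it turns \eqref{liftedops} into $\mathfrak b_h$ and $\mathfrak a_h$, up to negligible errors. The operation $\sharp$ commutes with the time derivatives in the same sense. So $b^a-b^\flat$ and $A^a-A^\flat$ are negligible. The profile equations then show that the residual of $q^a$ is negligible on $\R$.

To pass to strips we use the three lines theorem. A holomorphic function that is negligible on $\R$ and $O(k^C)$ on a strip is $O(e^{-ck^{0.52}})$ on the strip of half the width. By \eqref{fourier}, $q^a$ and its derivatives are $O(k^C)$ for $|\Im u|\le R/2$, and the same is true of $q^a_t$.

Apply this to $\zeta_u^a/\zeta_u^0-1-(\partial\zeta/\zeta^0_u-1)^\sharp$. By \eqref{leading} and the absolute constant in Lemma \ref{eval},
\[
|\zeta_u^a/\zeta_u^0-1|\le C\epsilon+o(1)\le\tfrac12\qquad\text{for }|\Im u|\le R/4 .
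\]
Thus $q^a$ is admissible. Moreover $Y^a$, $b^a$, $A^a$ and the residual are $O(k^C)$ on a strip of width comparable to $R$. The three lines theorem gives the bound for the residual.

It also lets us replace each function in \eqref{hyp} by the $\sharp$ of its profile. The profiles $V-V^0$ and $A-A^0$ have size $O(1)$. The profiles $\partial V-V_u^0$ and $\partial b-b_u^0$ have size $O(\sqrt k)$, and $\partial^2\zeta-\zeta^0_{uu}$ has size $O(k)$. Lemma \ref{eval} now gives \eqref{hyp}.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{sec:proof}

\subsection{Proof of Proposition \ref{step}}

\emph{Step 1. The interval $[t_1,T]$.}
Since $-\Theta'\ge c$, the integral $\int_{t_1}^T\ell$ is bounded independently of $k$. Take $M$ from Lemma \ref{approx}, and put
\[
r(t)=c_1\exp\Big(-C_M\int_{t_1}^t\ell\Big)\Big(\frac{T-t}{\sqrt k}+\frac1k\Big),\qquad Q=C_1\sqrt k .
\]
For $c_1$ small, $2r\le cR$. For $C_1$ large, \eqref{radius} holds. Then $\Lambda=O(\sqrt k)$, while the residual is $O(e^{-ck^{0.52}})$. Proposition \ref{stab} gives an analytic solution $q^k$ on $[t_1,T]$ with $q^k(t_1)=q^a(t_1)$ and
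\begin{equation}\label{corr}
|q^k-q^a|_{r(t)}\le e^{-c'k^{0.52}} .
\end{equation}

\emph{Step 2. The interval $[t_0,t_1]$.}
Let $d=q^a(t_1)-q^0(t_1)$. We have $\bar\kappa(t_1)=1$, so \eqref{fourier} and (S3) give
\[
|d|_{\Theta_*/(32\sqrt k)}\le k^Ce^{-\sqrt k\Theta_*/2}.
\]
Take $q^0(t)+d$ as an approximate solution on $[t_0,t_1]$. For large $k$ and $|\Im u|\le\Theta_*/(64\sqrt k)$, its residual is at most $e^{-\sqrt k\Theta_*/3}$. By (S1) it satisfies \eqref{hyp} there with $M=M_*$ and $\ell=1$.

Let $r$ be affine, equal to $\Theta_*/(128\sqrt k)$ at $t_1$ and to half of this at $t_0$. Put $Q=512C_{M_*}\tau\sqrt k/\Theta_*$. Since $C_{M_*}\tau\le\Theta_*/100$, the time reversed form of \eqref{radius} holds, and
\[
\Lambda=512C_{M_*}^2\tau^2\sqrt k/\Theta_*+O(\log k)\le\sqrt k\,\Theta_*/12 .
\]
Proposition \ref{stab} extends $q^k$ to $[t_0,t_1]$, with
\begin{equation}\label{back}
|q^k-q^0|_{\Theta_*/(256\sqrt k)}\le e^{-\sqrt k\Theta_*/5}.
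\end{equation}

\emph{Step 3. Convergence.}
Use $x\sqrt k+y|n|/\sqrt k\ge2\sqrt{xy|n|}$ in \eqref{fourier}, \eqref{corr} and \eqref{back}, keeping half of the first term in each exponent. This gives (ii).

By Lemma \ref{approx}, \eqref{leading} and \eqref{corr}, the functions $\zeta^k-\zeta^0$, $V^k-V^0$ and $b^k-b^0$ tend to zero uniformly on $\R\times[t_1,T]$. On $[t_0,t_1]$ this follows from \eqref{back}. Since $b^0$ is Lipschitz, $U^k\to U^0$ uniformly. This gives (i). Moreover, uniformly on $\R\times[t_1,T]$,
\begin{equation}\label{effect}
\zeta_u^k=\zeta_u^0(1+\xi_\theta^\flat)+o(1),\qquad A^k=A^0(1-A_*^\flat)+o(1).
\end{equation}

\emph{Step 4. $q^k\in\cS$.}
Condition (S1) follows from (ii). Condition (S2) follows from \eqref{effect}, the bound $|A_*|\le\frac12$ and $U^k\to U^0$. For (S3), choose $T'<T$ with $\frac12\int_{t_1}^{T'}\min_J\lambda^0>\Theta_*$ and use (ii).

To see that $q^k$ is embedded, fix $\delta>0$ such that $\zeta_u^0$ varies by less than ten percent on intervals of length $\delta$. If $0<|u-u'|\le\delta$, then $\zeta^k(u)\ne\zeta^k(u')$ by \eqref{effect} and $|\xi_\theta|\le\frac14$. If $|u-u'|\ge\delta$, this follows from (i).

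\emph{Step 5. The chords.}
Work at time $T$. Given $\alpha\in J'$, define $\alpha_1$ by $U^0(\alpha_1)=U^k(\alpha)$. Then $\alpha_1=\alpha+o(1)$, so $\chi=1$ near $\alpha_1$. Let $\theta_1=k(\alpha_1+\psi(\alpha_1))$. Integrate \eqref{effect}, using \eqref{shape} and $\psi_\alpha=o(1)$. For $0\le x\le2\pi$ we obtain
\[
Z^k\big(U^0(\alpha_1+x/k)\big)-z^k(\alpha)=\frac{z^0_\alpha(\alpha_1)}k\Big(x+\epsilon e^{-i\theta_1}(e^{-ix}-1)+O(\epsilon^2)+o(1)\Big),
\]
with an absolute constant in $O(\epsilon^2)$.

For $x=2\pi$ the last bracket has argument $O(\epsilon^2)+o(1)$. For $x=\pi$ and $x=\pi/2$, the imaginary part of $e^{-i\theta_1}(e^{-ix}-1)$ equals $2\sin\theta_1$ and $\sin\theta_1-\cos\theta_1$. One of these has modulus at least $\frac12$. For small absolute $\epsilon$, the corresponding chord makes an angle in $[\epsilon/10,\pi/4]$ with the chord for $x=2\pi$. The endpoints have labels $\alpha+o(1)$ for $q^k$. This proves (iii). \qed

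\subsection{The cascade}
Choose $T\le\frac12$ so small that $q^*$ is embedded and analytic on $[-T,T]$, and $A^*<0$ on $(0,T]$ along the particle through $(u_*,0)$. Choose $M_*$ so that the bounds in (S1) hold on all of $[-T,T]$.

There is $\lambda_*>0$ such that $\lambda\ge2\lambda_*$ along this particle for $t\in[T/2,T]$, whichever time $t_1\in[0,T/2]$ is used for the labels. Put $\Theta_*=\min(1,\lambda_*T/4)$. Now take any $\tau<\min\{T,\Theta_*/(100C_{M_*})\}$, and set $t_0=-\tau/2$ and $t_1=\tau/2$. If $J$ is a sufficiently short interval around the label of the particle, then $q^*\in\cS$.

Let $q^{(0)}=q^*$, and fix times $T_j\uparrow T$ with $T_0>t_1$. We obtain $q^{(j+1)}$ from $q^{(j)}$ by Proposition \ref{step}. The frequency $k_{j+1}$ is taken so large that the following conditions hold.
\begin{itemize}
\item[(C1)] The uniform increments in (i) are at most $\delta_j$. The numbers $\delta_j$ are chosen inductively, with $\delta_{j+1}\le\delta_j/2$ and $\delta_0$ as small as we wish.
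\item[(C2)] For $i\le j$, the increment in (ii) with $T'=T_i$ is at most $\delta_j$.
\item[(C3)] On $[t_0,T_j]$, the function $|\zeta_u|$ changes by a factor between $e^{-2^{-j}}$ and $e^{2^{-j}}$. So do $\kappa$ and $\lambda|_J$ on $[t_1,T_j]$.
\item[(C4)] The $o(1)$ in (iii) is at most $2^{-j}$.
\end{itemize}
We choose $\delta_j$ small compared with three quantities. The first is $\min\Im\zeta^{(0)}$. The second is the minimum of $|z^{(j)}(\alpha,t)-z^{(j)}(\alpha',t)|$ over $|\alpha-\alpha'|\ge2^{-j}$ and $t\in[t_0,T]$. The third, for $j\ge1$, is $\epsilon$ times the lower bound $c/k_j$ for the chords of $z^{(j)}$.

By (C3), for fixed $i$ the numbers $\Theta^{(j)}(T_i)$ are bounded below, and $\kappa^{(j)}$ is bounded above on $[t_1,T_i]$. So the radii in (C2) are bounded below. Hence $q^{(j)}$ converges in $C([t_0,T_i];G_{\rho_i})$ for some $\rho_i>0$. The limit $q$ is an admissible solution on $[t_0,T)$. It is smooth in time by \eqref{WW}, and $q(t_0)$ is as close to $q^*(t_0)$ as we wish.

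By (C1), $z^{(j)}$ converges uniformly on $\R\times[t_0,T]$. The limit $z$ is injective for each $t$ and stays away from the bottom. The function $V$ is bounded on $\R$, hence on the strip by reflection and the maximum principle. This proves conclusion (2).

Let $\alpha\in J'$. For each $j$, the two chords given by (iii) persist for $z(\cdot,T)$, with an angle in $[\epsilon/20,\pi/3]$. Their endpoints tend to $z(\alpha,T)$. So $z(\cdot,T)$ has no tangent line at $\alpha$. A simple arc of finite length has a tangent at almost every point, so every subarc of $z(J',T)$ has infinite length. This proves (3).

Length is lower semicontinuous under uniform convergence, so the length of $z(J',t)$ tends to infinity as $t\uparrow T$. Since $|\partial_t\log|z_\alpha||\le\|\nabla\mathbf v\|_{L^\infty}$, the time integral in (4) diverges. Suppose finally that the curvature were at most $K$ along a sequence of times tending to $T$. Every arc of length $1/K$ would then have a chord of length at least $1/(2K)$. By the uniform continuity of $z$, its interval of labels would have length bounded below. The total length would be bounded, a contradiction. This proves (4).

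\subsection{Uniqueness}
Let $q,q'\in C(I;G_\rho)$ be admissible solutions on a compact interval, equal at a time $s_0$. Gevrey classes are stable under analytic operations. After decreasing $\rho$ we may therefore assume $q_t,q'_t\in C(I;G_\rho)$.

Truncate both solutions to the frequencies $|n|\le k$. For $|\Im u|\le\rho/(4\sqrt k)$, the truncations satisfy \eqref{hyp} with $\ell=1$ and with $M$ independent of $k$ and $s_0$. Their residuals are bounded on that strip and are $O(e^{-\rho\sqrt k/2})$ on $\R$. Hence they are $O(e^{-\rho\sqrt k/4})$ on the strip of half the width.

As in Step 2, Proposition \ref{stab} applies on a time interval whose length depends only on $\rho$ and $M$. It gives two analytic solutions, within $o(1)$ of $q$ and of $q'$ respectively. They have the same value at $s_0$, so they coincide. Letting $k\to\infty$, we find $q=q'$ on that interval, and then on $I$. Theorem \ref{general} is proved. \qed

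\section{Application: flow over a non-flat bottom}\label{sec:bottom}

\subsection{The Taylor sign coefficient}
\begin{lemma}\label{base}
Over every non-flat bottom there are $g>0$ and an analytic solution that loses the Taylor sign transversally. Its surface at $t=0$ can be taken to be a graph of arbitrarily small slope.
\end{lemma}

\begin{proof}
The function $\Phi'$ is periodic and nonconstant, and it tends to $1$ as $\Im\zeta\to\infty$. After a real translation of $\zeta$, there are $n\ge1$ and $a>0$ with
\[
\Phi'(\zeta)=1-ae^{in\zeta}+O(e^{-(n+1)\Im\zeta}).
\]
Let $h_0$ be large. Put $\delta=ae^{-nh_0}$ and $g=\gamma\delta$, with $\gamma\in[n,3n]$. Consider the states
\[
q_1=i(h_0+d)+\sqrt\delta\,F,\qquad q_2=1+\sqrt\delta\,v,
\]
where $d$ is real and $F,v$ are analytic with real mean. Up to an additive constant,
\[
H=\Re V+\delta\Big(\tfrac12|v|^2+\Re e^{in(\zeta-ih_0)}+\gamma\Im(\zeta-ih_0)\Big)+o(\delta).
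\]
The term $\Re V$ contributes nothing to \eqref{AH}, because $V\in\cO_h$. Since $\cT_h\partial_u\to-|\partial_u|$ as $h_0\to\infty$,
\begin{equation}\label{limitA}
A/\delta\ \longrightarrow\ \gamma-2ne^{-nd}\cos nu+\mathcal Q[v],\qquad \mathcal Q[v]=\tfrac12(\partial_y-|\partial_u|)|v|^2\big|_{y=0}.
\end{equation}
The convergence is locally uniform in analytic norms, together with the derivatives in $(d,F,v)$. In \eqref{holo} we have $G=O(\sqrt\delta)$ and $\Psi_u=\sqrt\delta\,(v_u+o(1))$. So the equations give
\[
\dot d=o(1),\qquad \dot F=O(1),\qquad \dot v=-v_u+o(1).
\]

Take the initial values $d=0$, $F=0$ and $v=\nu(e^{-iu}-e^{-i\pi/(2n)}e^{-2iu})$, with $\nu>0$ small and fixed. Then $\mathcal Q[v]=\nu^2(3-2\cos(u+\frac\pi{2n}))$. By \eqref{limitA}, at $t=0$,
\begin{align*}
A/\delta&\longrightarrow\gamma+3\nu^2-2n\cos nu-2\nu^2\cos\big(u+\tfrac\pi{2n}\big),\\
A_t/\delta&\longrightarrow-2\nu^2\sin\big(u+\tfrac\pi{2n}\big),
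\end{align*}
in $C^2$ and uniformly in $\gamma$.

Among the minima $2\pi j/n$ of $-\cos nu$, the function $\cos(u+\frac\pi{2n})$ is largest only at $u=0$. So for small $\nu$ the first limit has a unique global minimum in a period. This minimum is nondegenerate and close to $0$, and the second limit is negative there. The same statements hold for $A$ and $A_t$ when $h_0$ is large.

The minimum of $A$ is negative for $\gamma=n$ and positive for $\gamma=3n$. Choose $\gamma$ so that it is zero. The local analytic solution with these data loses the Taylor sign transversally. Its surface at $t=0$ is $\Phi(\R+ih_0)$, a graph of slope $O(\delta)$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
Apply Theorem \ref{general} to the solution $q^*$ of Lemma \ref{base}. If $t_0<0$ is close to $0$, then $A^*(\cdot,t_0)>0$ and the surface at time $t_0$ is a graph of slope less than $\eta_0$. Both properties pass to nearby data. By Lemma \ref{equiv} we obtain a solution of \eqref{euler} satisfying (1)--(4), after a translation in time. The scaling $(\mathbf v,P,t,g)\mapsto(c\mathbf v,c^2P,t/c,c^2g)$ leaves the bottom unchanged and gives any prescribed $g>0$. \qed

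\end{document}
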